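\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[round]{natbib}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=1pt,topsep=3pt}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Roman{Theorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\nm}[1]{\lVert #1\rVert}

\title{On the sum of digits of primes and squares\\ in rational base numeration systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
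In the numeration system with rational base $p/q$, an integer $n$ is written with the digits $0,1,\dots,p-1$. Let $s(n)$ be the sum of these digits. We solve Gelfond's problems on arithmetic progressions, primes and squares in every such system.

First, we show that $s$ is equidistributed modulo every integer coprime to $p-q$, with a power saving, along the primes and along polynomials of degree one or two. Second, we prove a local limit theorem for the sum of digits of primes. In particular, every large integer is the sum of the digits of some prime in base $3/2$.

Both proofs use the linearity of the representation tree: the digitwise difference of two paths is a path of the same kind over a larger alphabet. We use it to move an integer so that one block of its digits is preserved while another changes in a prescribed way.
\end{abstract}

\section{Introduction}

This work studies the digits of sparse sequences of integers in the rational base numeration systems of \citet{AFS}. Precise definitions are given later. For now it is enough to know that, in base $z=p/q$, the integers are the nodes of a tree in which the parent of $n$ is $\lfloor n/z\rfloor$, and that the representation of $n$ labels the path from the root to $n$. In base $3/2$, the integers from $1$ to $7$ are written
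\[
2,\quad 21,\quad 210,\quad 212,\quad 2101,\quad 2120,\quad 2122 .
\]
We denote by $s(n)$ the sum of the digits of $n$.

In an integer base, \citet{Gel} proved that the sum of digits is equidistributed in residue classes along arithmetic progressions, and he asked what happens along the primes and along polynomials. \citet{MR09,MR10} gave the answer for squares and for primes. \citet{DMR} then counted the primes with a given sum of digits, and \citet{DMS} did the same for the Fibonacci system.

Much less is known in a rational base. \citet{MST} found the frequencies of digit patterns and the mean value of $s$. On residue classes, the closest result that we know is due to \citet{CERS}. They prove that $s(n)$ is even for half of the integers in base $3/2$, and settle related conjectures of \citet{Dek}. To our knowledge, the questions on primes and squares have remained open in every rational base that is not an integer.

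One obstacle is easy to describe. The last $k$ digits of $n$ have period $p^k$, whereas the remaining digits change at the much shorter scale $z^k$. In an integer base the two scales agree. In base $3/2$, on the contrary, the last $37\%$ or so of the digits of an integer of known size already determine all the others. The digits are thus far from independent, and a long block of them cannot be averaged over a full period. Nevertheless, the expected answers hold. We write $\wp$ for a prime number.

\begin{Theorem}\label{T1}
Let $p>q>1$ be coprime integers and let $m\ge2$ be coprime to $p-q$. There is $\delta>0$ such that the following hold in base $p/q$, for every integer $r$.
\begin{enumerate}
\item $\#\{\wp\le X \mid s(\wp)\equiv r \bmod m\}=\pi(X)/m+O(X^{1-\delta})$.
\item If $G$ is a polynomial of degree $1$ or $2$ with coefficients in $\N$, then
\[
\#\{1\le n\le X \mid s(G(n))\equiv r \bmod m\}=X/m+O(X^{1-\delta}).
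\]
\end{enumerate}
\end{Theorem}

The condition on $m$ cannot be dropped, because $s(n)\equiv qn \bmod (p-q)$. This congruence is also the only obstruction to prescribing a large value of $s(\wp)$.

\begin{Theorem}\label{T2}
Let $p>q>1$ be coprime integers, $D=p-q$, and let $D^*$ be the number of invertible classes modulo $D$. Put
\[
L=\frac{\log X}{\log(p/q)},\qquad \mu=\frac{p-1}2,\qquad \sigma^2=\frac{p^2-1}{12}.
\]
Then, uniformly over the integers $k$ coprime to $D$,
\[
\#\{\wp\le X\mid s(\wp)=k\}
=\frac{D}{D^*}\,\frac{\pi(X)}{\sqrt{2\pi\sigma^2L}}
\left(\exp\Big(-\frac{(k-\mu L)^2}{2\sigma^2L}\Big)+O(L^{-1/6})\right).
\]
In particular, every large enough integer coprime to $p-q$ is the sum of the digits of a prime.
\end{Theorem}

The two theorems derive from one estimate, in which the digits may carry arbitrary weights. Let $\phi$ be a real function on the digits with $\phi(0)=0$, and let $s_\phi(n)$ be the sum of its values on the digits of $n$. We write $e(x)=\exp(2\pi ix)$, we denote by $\nm x$ the distance from $x$ to $\Z$ and by $\Lambda$ the von Mangoldt function, and we put
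\begin{equation}\label{nu}
\nu=\nm{(p-q)\phi(1)}+\sum_{a=0}^{p-1}\nm{\phi(a)-a\phi(1)} .
\end{equation}
For $s_\phi=\alpha s$, this is $\nu=\nm{(p-q)\alpha}$.

\begin{Theorem}\label{T3}
Let $p>q>1$ be coprime integers. There is $c>0$ such that, uniformly in $\phi$, in $\beta\in\R$ and in $X\ge2$:
\begin{enumerate}
\item $\displaystyle\sum_{n\le X}\Lambda(n)\,e\big(s_\phi(n)+\beta n\big)\ll X^{1-c\nu^2}(\log X)^6$;
\item $\displaystyle\sum_{n\le X}e\big(s_\phi(G(n))+\beta n\big)\ll_G X^{1-c\nu^2}$, for every $G$ as in Theorem~\ref{T1}.
\end{enumerate}
\end{Theorem}

We use an elementary property on which \citet{AMS} build their span automaton and their successor transducer: the transition rule of the tree is linear, so paths can be added and subtracted digit by digit. They follow the difference of two paths away from the root, where it grows. We follow it towards the root, where a bounded difference disappears unless the two paths are separated by the frontier of a subtree. As a result, a shift preserves a short block of digits, wherever the block lies, as soon as it satisfies one mild Diophantine condition. With one shift for each block, we remove all blocks but one from a correlation sum. The last block is handled by a finite automaton, which again comes from linearity.

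Several other ideas are borrowed. Removing digits by successive shifts until a Gowers-type average remains is the method of \citet{Sp20,Sp23}, also used by \citet{DMS}. Bounding such an average with a finite graph of carries follows \citet{Kon}, and the finiteness of carries in a rational base is due to \citet{AFS}. The approximation of a digit by a periodic function in Section~\ref{s.llt} is an elementary counterpart of the adelic analysis of \citet{MST}. The plan of that section is the one of \citet{DMR}. What is specific here is that the removal needs no periodicity beyond a few blocks, and that it applies to two progressions at once. It therefore gives bilinear estimates in every range.

Sections~\ref{s.prel} and~\ref{s.base} contain the definitions and the classical tools. The automaton is studied in Section~\ref{s.carry} and the blocks are removed in Section~\ref{s.prog}. Theorems~\ref{T3} and~\ref{T1} are proved in Section~\ref{s.ps}, and Theorem~\ref{T2} in Section~\ref{s.llt}. We end with the case of higher degree, which we do not settle.

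\section{Preliminaries and notation}\label{s.prel}

\subsection{On numbers and averages}

The symbol $\E$ denotes an average, uniform unless otherwise stated. Sums over $n\le X$ start at $n=1$. The letter $c$ denotes a positive constant that may change from line to line. Constants may depend on $p$ and $q$, and on the parameters $K$ and $\varepsilon$ where these occur. They never depend on $\phi$, $\beta$ or $X$. Since $\nu\le p$, any fixed negative power of $X$ is $O(X^{-c\nu^2})$. We may always assume that $X$ is large.

The first lemma is the standard result of $K$ applications of the Cauchy--Schwarz inequality \citep[see][]{BNS}. In it, $\mathcal C$ is complex conjugation and $|\omega|=\sum_i\omega_i$.

\begin{lemma}\label{box}
Let $Y$ be a finite set and $\Psi,b_1,\dots,b_K\colon Y^K\to\C$. Suppose that $|b_i|\le1$ and that $b_i$ does not depend on the $i$-th variable. Then
\[
\Big|\E_y\,\Psi(y)\prod_{i=1}^Kb_i(y)\Big|^{2^K}
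\le \E_{y^0,y^1\in Y^K}\prod_{\omega\in\{0,1\}^K}
\mathcal C^{|\omega|}\Psi(y_1^{\omega_1},\dots,y_K^{\omega_K}).
\]
\end{lemma}

The second is a quantitative form of Kronecker's theorem.

\begin{lemma}\label{kron}
Let $M\ge2$ and $R\ge1$ be integers and $\theta_0,\theta_1\in\R$. Suppose that $\nm{h_0\theta_0+h_1\theta_1}\ge M/R$ for all integers $h_0,h_1$ with $0<|h_0|\le M^3$ and $|h_1|\le M^3$. Then, for every real $y$, there is an integer $r$ such that
\[
|r|<R,\qquad \nm{r\theta_0-y}\le 1/M,\qquad \nm{r\theta_1}\le1/M .
\]
\end{lemma}

\begin{proof}
Let $\psi(x)=\max(0,1-M\nm x)$. Its Fourier coefficients are non-negative and have sum $1$. Moreover $\hat\psi(0)=1/M$ and $\hat\psi(h)\le M/(\pi h)^2$. Let $r$ be the difference of two independent uniform elements of $\{1,\dots,R\}$, so that $0\le\E\,e(r\theta)\le(2R\nm\theta)^{-2}$. We have
\[
\E\,\psi(r\theta_0-y)\psi(r\theta_1)
=\sum_{h_0,h_1}\hat\psi(h_0)\hat\psi(h_1)e(-h_0y)\,\E\,e\big(r(h_0\theta_0+h_1\theta_1)\big).
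\]
The terms with $h_0=0$ are non-negative and contribute at least $M^{-2}$. Among the others, those with $\max(|h_0|,|h_1|)>M^3$ contribute at most $4\pi^{-2}M^{-2}$ in modulus, and the rest at most $M^{-2}/4$. The average is therefore positive.
\end{proof}

\begin{lemma}\label{spacing}
Let $y\in\R$ and $1/A\le|\theta|\le\eta\le1/2$. Among $A$ consecutive integers $n$, at most $9\eta A$ satisfy $\nm{n\theta+y}<\eta$.
\end{lemma}

\begin{proof}
The numbers $n\theta+y$ come within $\eta$ of at most $A|\theta|+2\le 3A|\theta|$ integers. At most $2\eta/|\theta|+1\le3\eta/|\theta|$ of them are that close to a given integer.
\end{proof}

\subsection{On primes and exponential sums}

We use the following classical facts. For (F1) and (F3), see \citet[Chapters 24 and 25]{Dav}; for (F2), \citet[Chapter 13]{IK}; for the tools behind (F4) and (F5), \citet{Mon}.

\begin{enumerate}[label={\rm(F\arabic*)}]
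\item (Vaughan.) If $|g|\le1$ and $2\le U\le\sqrt X$, then
\[
\sum_{n\le X}\Lambda(n)g(n)\ll U+\log X\sum_{k\le U^2}\max_{Y\le X/k}\Big|\sum_{n\le Y}g(kn)\Big|
+\Big|\sum_{\substack{m,t>U\\ mt\le X}}\Lambda(m)v_t\,g(mt)\Big| ,
\]
where $|v_t|\le\tau(t)$. The divisor function $\tau$ satisfies $\sum_{t\le T}\tau(t)^2\ll T(\log T)^3$ and $\tau(t)\ll_\delta t^\delta$ for every $\delta>0$.

\item For $X\ge2$ there is a function $h$ with $\int_\R|h|\ll\log X$ such that, for positive integers $n$, the integral $\int_\R h(\xi)n^{i\xi}\,d\xi$ equals $1$ if $n\le X$ and $0$ otherwise.

\item (Vinogradov.) If $\gcd(a,b)=1$ and $|\theta-a/b|\le b^{-2}$, then
\[
\sum_{n\le X}\Lambda(n)e(\theta n)\ll\big(Xb^{-1/2}+X^{4/5}+X^{1/2}b^{1/2}\big)(\log X)^4 .
\]

\item (Vinogradov--Korobov.) For fixed $D$ and $\gcd(r,D)=1$,
\[
\sum_{n\le X,\ n\equiv r\bmod D}\Lambda(n)=X/D^*+O\big(X\exp(-(\log X)^{0.59})\big).
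\]

\item (The Erd\H os--Tur\'an inequality with van der Corput's second derivative test.) Let $\theta>0$, let $\theta',\theta''\in\R$ and $H\ge1$. The proportion of $n\le Y$ for which $\theta n^2+\theta'n+\theta''$ lies in a given arc of $\R/\Z$ differs from the length of the arc by $O\big(1/H+(H\theta)^{1/2}+\theta^{-1/2}/Y\big)$.
\end{enumerate}

\section{Rational base numeration systems}\label{s.base}

\begin{notation}
From now on, $p>q>1$ are coprime integers, $z=p/q$ and $A_p=\{0,1,\dots,p-1\}$.
\end{notation}

\subsection{Representation of integers}

For $n,m,a\in\Z$, we write $n\xrightarrow{\,a\,}m$ if $qm=pn+a$. The arcs between non-negative integers with labels in $A_p$ form the representation tree, with a loop at the root $0$. The linearity used by \citet[Section 4]{AMS} is the following immediate property.

\begin{lemma}\label{lin}
If $n\xrightarrow{\,a\,}m$ and $n'\xrightarrow{\,a'\,}m'$, then $n\pm n'\xrightarrow{\,a\pm a'\,}m\pm m'$.
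\end{lemma}

Every $n\in\Z$ has exactly one incoming arc with label in $A_p$. It comes from the \emph{parent} $P(n)=\lfloor qn/p\rfloor$. The \emph{digits} of $n$ are the labels met on the way up:
\[
d_i(n)=qP^i(n)-pP^{i+1}(n)\in A_p\qquad(i\ge0).
\]
We call $d_0(n),\dots,d_{k-1}(n)$ the \emph{last $k$ digits}. If $0\le n<z^k$, then $P^k(n)=0$ and all the other digits are zero. Thus $s(n)=\sum_id_i(n)$ for $n\in\N$, and summing the definition over $i$ gives
\begin{equation}\label{cong}
s(n)\equiv qn \bmod (p-q).
\end{equation}

\begin{lemma}\label{basic}
Let $k\in\N$ and $n,m,y\in\Z$.
\begin{enumerate}
\item The function $P^k$ is non-decreasing, maps $\N$ onto $\N$, and satisfies $P^k(n+m)\ge P^k(n)+P^k(m)$.
\item $0\le nz^{-k}-P^k(n)\le p-1$.
\item $P^k(n+p^ky)=P^k(n)+q^ky$.
\item The last $k$ digits define a bijection from $\Z/p^k\Z$ onto $A_p^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
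Item (a) is clear for $k=1$ and follows by induction. Item (b) follows from
\begin{equation}\label{expand}
nz^{-k}-P^k(n)=\frac1p\sum_{i<k}d_i(n)z^{i+1-k},
\end{equation}
whose right side is at most $(p-1)/(p-q)$. There is a path of length $k$ from $q^ky$ to $p^ky$ whose labels are all $0$. Adding it to the path from $P^k(n)$ to $n$ proves (c), and shows that the last $k$ digits depend only on $n \bmod p^k$. Conversely, \eqref{expand} multiplied by $p^k$ shows that they determine $q^kn \bmod p^k$. This proves (d).
\end{proof}

\subsection{Frontiers of subtrees}

The descendants at depth $v$ of a node form an interval. Its two ends are reached by the bottom word and the top word of the node, in the terminology of \citet{AMS}. We need to set aside the integers that are close to these ends.

\begin{definition}
An integer $m$ is \emph{$v$-critical} if $P^v(m-p)\ne P^v(m+p)$.
\end{definition}

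\begin{lemma}\label{count}
\begin{enumerate}
\item The set of $v$-critical integers has period $p^v$. Among $M$ consecutive integers, $O(Mz^{-v}+1)$ are $v$-critical.
\item Let $u\ge v$ and $z^u\le X$. The integers $N\in[0,X]$ such that $P^{u-v}(N)$ is $v$-critical lie in $O(Xz^{-u})$ intervals of at most $pz^{u-v}$ integers each. Their number is thus $O(Xz^{-v})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Periodicity follows from Lemma~\ref{basic}(c). By Lemma~\ref{basic}(b), the non-decreasing function $P^v$ has at most $(M+2p)z^{-v}+p$ jumps on $M+2p$ consecutive integers. Each jump accounts for $2p$ critical integers, whence (a). For (b), apply (a) to $[0,Xz^{v-u}]$, and note that $P^{u-v}(N)=m$ implies $m\le Nz^{v-u}\le m+p-1$.
\end{proof}

Away from the frontiers, the exact relation of Lemma~\ref{basic}(c) survives an approximate shift.

\begin{lemma}\label{shift}
Let $u\ge v$ and $N,H,y\in\Z$. Suppose that $|Hz^{v-u}-p^vy|\le1$ and that $P^{u-v}(N)$ is not $v$-critical. Then
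\[
P^u(N+H)=P^u(N)+q^vy .
\]
\end{lemma}

\begin{proof}
Let $m=P^{u-v}(N)$. By Lemma~\ref{basic}(b), $P^{u-v}(N+H)=m+h+p^vy$ with $|h|\le p$. By Lemma~\ref{basic}(c), the image of this integer by $P^v$ is $P^v(m+h)+q^vy$. Finally $P^v(m+h)=P^v(m)$, since $m$ is not $v$-critical.
\end{proof}

\subsection{Digital functions}

Let $\phi\colon A_p\to\R$ satisfy $\phi(0)=0$. We put
\[
f(n)=e(s_\phi(n))\quad(n\in\N),\qquad
f_k(n)=e\Big(\sum_{i<k}\phi(d_i(n))\Big)\quad(n\in\Z).
\]
The function $f_k$ has period $p^k$, and $f_{k+l}(n)=f_k(n)f_l(P^k(n))$.

If $\nu=0$, then $s_\phi$ is linear modulo $1$ by \eqref{cong}. Otherwise it is not even a polynomial modulo $1$, as the next lemma shows. We write $\Delta g(n)=g(n+1)-g(n)$.

\begin{lemma}\label{nonpoly}
For every $K\ge1$ there are $n_K\in\N$ and $c>0$ such that, for every $\phi$,
\[
\max_{0\le n\le n_K}\nm{\Delta^Ks_\phi(n)}\ge c\nu .
\]
\end{lemma}

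\begin{proof}
We first suppose that $\Delta^Ks_\phi(n)\in\Z$ for all $n\in\N$ and show that $\nu=0$. We compute in $\R/\Z$, and write $g$ for $s_\phi$ modulo $1$ and $h=\Delta g$.

The nodes $pn$ and $pn+1$ have parent $qn$ and last digits $0$ and $q$. Hence
\begin{equation}\label{pn}
g(pn)=g(qn),\qquad h(pn)=\phi(q).
\end{equation}
By Newton's formula, $h$ is the reduction of a real polynomial. It is constant on $p\N$, so the non-constant coefficients of this polynomial are rational. Thus $h$ is periodic. Let $M$ be its least period.

An integer $T\ge1$ is a period of $h$ if and only if $g(n+T)-g(n)$ is constant. By Lemma~\ref{basic},
\[
g(n+pk)-g(n)=g(P(n)+qk)-g(P(n)),
\]
and $P$ is onto. So $M$ divides $pk$ if and only if it divides $qk$. It follows that $\gcd(M,p)=\gcd(M,q)$, and both are equal to $1$.

Now \eqref{pn} shows that $h$ is a constant $\beta$, so $g(n)=\beta n$, and that $(p-q)\beta=0$. We have $\phi(d_0(n))=\beta(n-P(n))$ and $d_0(n)\equiv q(n-P(n)) \bmod (p-q)$. If $q'$ is an inverse of $q$ modulo $p-q$, then $\phi(a)=q'\beta a$ for all $a\in A_p$. Hence $\nu=0$.

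For general $\phi$, each $\Delta^Ks_\phi(n)$ is a linear form in $\phi(1),\dots,\phi(p-1)$ with integer coefficients. Let $V$ be the subgroup of $\Z^{p-1}$ generated by these forms. We have shown that the forms occurring in \eqref{nu} vanish on the annihilator of $V$ in $(\R/\Z)^{p-1}$. By duality, they belong to $V$. Each is thus a fixed integer combination of finitely many $\Delta^Ks_\phi(n)$, and the triangle inequality concludes the proof.
\end{proof}

\section{The carry automaton}\label{s.carry}

We show that a block of digits of a sum $y_1+\dots+y_K$ cannot be imitated by functions each of which ignores one summand. We also keep track of the carry that leaves the block.

\begin{definition}
For $x,y\in\Z$, let $\kappa_w(x,y)=P^w(x+y)-P^w(x)-P^w(y)$.
\end{definition}

By Lemma~\ref{basic}, $\kappa_w(x,y)$ lies in $[0,2(p-1)]$ and depends only on $x$ and $y$ modulo $p^w$.

\begin{proposition}\label{unif}
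Let $K\ge2$, $w\ge1$ and $x_0,h\in\Z$. Let $b_1,\dots,b_K$ be functions on $(\Z/p^w\Z)^K$ such that $|b_i|\le1$ and $b_i$ does not depend on $y_i$. With $x=x_0+y_2+\dots+y_K$, we have
\[
\E_y\,f_w(x+y_1)\,\mathbf 1[\kappa_w(x,y_1)=h]\prod_{i=1}^Kb_i(y)\ll\exp(-c\nu^2w).
\]
The constants depend only on $p$, $q$ and $K$.
\end{proposition}

\begin{proof}
After a translation of $y_2$, we may take $x_0=0$. Let $\Psi(y)=f_w(x+y_1)\mathbf 1[\kappa_w(x,y_1)=h]$. It suffices to bound the right side of Lemma~\ref{box}, which we call $\Omega$. It is an average over $2K$ residues $y_i^0,y_i^1$. We represent them by integers. Their last $w$ digits are independent and uniform, by Lemma~\ref{basic}(d).

For a subset $S$ of these $2K$ variables, let $Y_S$ be their sum, and put
\[
\kappa_S(j)=P^j(Y_S)-\sum_{y\in S}P^j(y).
\]
Subtract the paths leading to the summands from the path leading to $Y_S$. By Lemma~\ref{lin}, the result is a path through the nodes $\kappa_S(j)$. In other words,
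\begin{equation}\label{carry}
q\,\kappa_S(j)+\sum_{y\in S}d_j(y)=p\,\kappa_S(j+1)+d_j(Y_S).
\end{equation}
So $\kappa_S(j+1)$ and $d_j(Y_S)$ are the quotient and the remainder of the left side by $p$.

This rule defines a finite deterministic automaton. Its letters are the columns of digits, in $A_p^{2K}$. Its states are the families $(\kappa_S)_S$ of integers in $[0,2K(p-1)]$; this range is preserved because $q+1\le p$. Its initial state is $\mathbf 0$. For $\omega\in\{0,1\}^K$, let $a_\omega$ be the remainder that a transition produces for $S=\{y_1^{\omega_1},\dots,y_K^{\omega_K}\}$. We give the transition the weight
\[
e\Big(\sum_\omega(-1)^{|\omega|}\phi(a_\omega)\Big).
\]
Each carry $\kappa_w(x,y_1)$ in $\Omega$ is the difference of two numbers $\kappa_S(w)$. Hence the product averaged in $\Omega$ is the weight of a run of length $w$, times a $\{0,1\}$-valued function $\chi$ of its last state. That is,
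\[
\Omega=(\mathcal L^w\chi)(\mathbf 0),
\]
where $\mathcal L\chi$, at a given state, is the average over all letters of the weight of the transition times the value of $\chi$ at the next state. For the supremum norm, $\mathcal L$ has norm at most $1$.

The zero letter replaces each $\kappa_S$ by $P(\kappa_S)$. So there is $k_1$ such that $k_1$ zero letters send every state to $\mathbf 0$. Fix $k_2$ with $z^{k_2}>2n_K+K$. By Lemma~\ref{nonpoly}, there is $n\le n_K$ such that $\vartheta=\Delta^Ks_\phi(n)$ satisfies $\nm\vartheta\ge c\nu$. Consider the word formed by the last $k_2$ digits of
\[
y_1^0=n,\qquad y_1^1=n+1,\qquad y_i^0=0,\quad y_i^1=1\quad(2\le i\le K).
\]
It leads from $\mathbf 0$ to $\mathbf 0$, since $0\le Y_S<z^{k_2}$ for every $S$, and its weight is $e((-1)^K\vartheta)$. The word of $k_2$ zero letters leads from $\mathbf 0$ to $\mathbf 0$ with weight $1$.

From every state, two distinct words of length $k=k_1+k_2$ therefore lead to $\mathbf 0$ with weights in the ratio $e(\pm\vartheta)$. The norm of $\mathcal L^k$ is then at most
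\[
1-p^{-2Kk}\big(2-|1+e(\vartheta)|\big)\le1-c\nu^2 .
\]
As $k$ does not depend on $\phi$, this gives $\Omega\ll\exp(-c\nu^2w)$.
\end{proof}

\section{On the digits along two arithmetic progressions}\label{s.prog}

In this section, $\varepsilon\in(0,1]$ is fixed and $X$ is large. We cut the representations of the integers up to $X$ into a bounded number of blocks. We then show that the digits along two progressions are uncorrelated, provided that the two slopes avoid a few Diophantine relations.

\subsection{Blocks and generic slopes}

\begin{notation}\label{param}
Let $B$ be the least integer with $z^B\ge p^8$, so that $B\ge8$. Put
\begin{gather*}
J_0=3B^2+1,\qquad \ell=B^3,\qquad w=\Big\lfloor\frac{\varepsilon\log X}{2\ell\log p}\Big\rfloor,\\
Q=p^w,\qquad Z=z^w,\qquad R=Q^{10B},\qquad \eta=Q^{-7B},
\end{gather*}
and let $J$ be the largest integer with $Z^J\le X$.
\end{notation}

These choices ensure that
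\[
X^c\le Z\le Q,\qquad Q^8\le Z^B,\qquad QR\le Q^{2\ell}\le X^\varepsilon,\qquad
J_0\le\ell-B,\qquad \ell+B\le J\ll1 .
\]
For $N\in\Z$, we write $[N]_j=P^{jw}(N)$. \emph{Block $j$} of $N$ consists of the last $w$ digits of $[N]_j$. We put
\[
F(N)=\prod_{j=J_0}^Jf_w([N]_j).
\]
This depends only on $[N]_{J_0}$, and
\begin{equation}\label{split}
f(N)=f_{J_0w}(N)\,F(N)\qquad(0\le N\le X),
\end{equation}
where the first factor has period $Q^{J_0}$.

We say that $N$ is \emph{exceptional} if $[N]_{j-1}$ is $w$-critical for some $j\in[J_0,J]$. By Lemma~\ref{count},
\begin{equation}\label{exc}
\#\{N\in[0,X]\mid N\text{ is exceptional}\}\ll X/Z .
\end{equation}

Block $\ell$ is the one that will be kept. The following frequencies govern respectively block $\ell$, block $j$, and the blocks from $\ell-B$ to $\ell+B$ taken together:
\[
\gamma=Z^{-\ell}Q^{-1},\qquad \gamma_j=Z^{1-j}Q^{-2},\qquad \gamma_*=Z^{1+B-\ell}Q^{-2B-2}.
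\]

\begin{definition}
A pair of integers $(a,a')$ is \emph{generic} if the following hold for all integers $h,h_0,h_1,j$ with $0<|h|\le Q^{6B+6}$, $0<|h_0|\le Q^6$, $|h_1|\le Q^6$ and $J_0\le j\le J$.
\begin{enumerate}[label={\rm(G\arabic*)}]
\item $\nm{ah\gamma_*}\ge\eta$.
\item $\nm{a(h_0\gamma+h_1\gamma_j)}\ge\eta$ whenever $|j-\ell|>B$.
\item $\nm{ah_0\gamma+a'h_1\gamma_j}\ge\eta$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{generic}
Let $I$ be an interval of at least $X^\varepsilon$ integers, and let $k,k'$ be integers with $1\le k\le Q$. Choose $m'$ uniformly in $I$, and then $m$ uniformly among the elements of $I$ congruent to $m'$ modulo $Q^{J_0}$. Then $(km+k',km'+k')$ is generic with probability $1-O(1/Q)$.
\end{lemma}

\begin{proof}
Consider one of the conditions, and let $\theta$ be the coefficient of $a$ in it. The ratio $\gamma_j/\gamma=Z^{\ell+1-j}/Q$ is at least $Q^7$ if $j<\ell-B$, and at most $Q^{-9}$ if $j>\ell+B$. Hence $|\theta|\ge\gamma/2$ in (G2). It follows that, in all three cases,
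\[
|\theta|\ge\min(\gamma_*,\gamma/2)\ge2Q^{-2\ell}\ge2/|I| .
\]

All the frequencies are at most $Z^{1-J_0}\le Q^{-24B}$, so $k|\theta|\le\eta$. Since $m$ is uniform in $I$, Lemma~\ref{spacing} shows that a condition (G1) or (G2) fails with probability $O(\eta)$.

For (G3), fix $m'$. Then $m$ is uniform in a progression with step $Q^{J_0}$ and at least $|I|/(2Q^{J_0})$ terms. Moreover
\[
kQ^{J_0}|\theta|\le Q^{J_0+7}Z^{-\ell}\le Q^{8-5B^2}\le\eta .
\]
Lemma~\ref{spacing} again bounds the probability of failure by $O(\eta)$. There are $O(Q^{6B+6})$ conditions in all, and $Q^{6B+6}\eta\le1/Q$.
\end{proof}

\subsection{Removal of the blocks}

\begin{proposition}\label{two}
Let $(a,a')$ be generic, $b,b'\in\Z$ and $\beta\in\R$. Let $I'$ be an interval of at least $QR$ integers. Call $t$ \emph{bad} if $at+b$ or $a't+b'$ is exceptional, and let $\varrho$ be the proportion of bad $t$ in $I'$. Then
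\[
\E_{t\in I'}\,F(at+b)\,\overline{F(a't+b')}\,e(\beta t)\ll X^{-c\nu^2}+\varrho .
\]
\end{proposition}

\begin{proof}
Write $F(at+b)\overline{F(a't+b')}=\Phi_1(t)\cdots\Phi_K(t)$, where
\[
\Phi_1(t)=f_{(2B+1)w}\big([at+b]_{\ell-B}\big)
\]
collects the blocks $j$ of $at+b$ with $|j-\ell|\le B$. Each of the other factors comes from one remaining block of $at+b$ or from one block of $a't+b'$. Thus $2\le K\ll1$.

\medskip\noindent\textbf{Step 1: the shifts.}
For every $i$ and every $y\in\Z/Q\Z$, we choose an integer $r_i(y)$ with $|r_i(y)|<R$.

Let $i\ge2$. Suppose that $\Phi_i$ comes from block $j$ of the progression with slope $a_i\in\{a,a'\}$. By (G2) or (G3), Lemma~\ref{kron} applies with $M=Q^2$, $\theta_0=a\gamma$ and $\theta_1=a_i\gamma_j$. We obtain
\begin{equation}\label{far}
\nm{a\,r_i(y)\gamma-y/Q}\le Q^{-2},\qquad \nm{a_i\,r_i(y)\gamma_j}\le Q^{-2}.
\end{equation}

Let $i=1$. By Lemma~\ref{basic}(d), there is an integer $\hat y\equiv y \bmod Q$ whose blocks $1,\dots,B$ are zero, that is, $P^w(\hat y)\equiv0 \bmod Q^B$. Choose an integer $Y$ with
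\begin{equation}\label{Y}
q^{(B+1)w}Y\equiv\hat y \bmod Q^{B+1}.
\end{equation}
By (G1), Lemma~\ref{kron} applies with $M=Q^{2B+2}$, $\theta_0=a\gamma_*$ and $\theta_1=0$. We obtain $\nm{a\,r_1(y)\gamma_*-YQ^{-B-1}}\le Q^{-2B-2}$. After changing $Y$ within its class modulo $Q^{B+1}$, this reads
\begin{equation}\label{near}
\big|a\,r_1(y)Z^{1+B-\ell}-Q^{B+1}Y\big|\le1 .
\end{equation}

For $y=(y_1,\dots,y_K)$, put $r=\sum_ir_i(y_i)$ and $t_i=t+r-r_i(y_i)$. Note that $t_i$ does not depend on $y_i$. Replacing $t$ by $t+r$ changes the average in the statement by $O(1/Q)$. We make this replacement and average over $y$. For fixed $y$, each $t_i$ runs over a translate of $I'$ by less than $KR$. So the proportion of pairs $(t,y)$ for which some $t_i$ is bad is $O(\varrho+1/Q)$. In Steps 2 and 3, we suppose that no $t_i$ is bad.

\medskip\noindent\textbf{Step 2: the single blocks.}
Let $i\ge2$ and $H=a_ir_i(y_i)$. By \eqref{far}, $HZ^{1-j}$ is within $1$ of a multiple of $Q^2$. Lemma~\ref{shift}, with $u=jw$ and $v=w$, gives $[N+H]_j\equiv[N]_j \bmod Q$ for every $N$ that is not exceptional. Hence
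\begin{equation}\label{id1}
\Phi_i(t+r)=\Phi_i(t_i).
\end{equation}

\medskip\noindent\textbf{Step 3: the central blocks.}
Let $N=at_1+b$, $H=ar_1(y_1)$ and $x=[N]_\ell$. By \eqref{near} and Lemma~\ref{shift},
\[
[N+H]_{\ell-B}=[N]_{\ell-B}+q^wQ^BY .
\]
So the blocks $\ell-B,\dots,\ell-1$ of $N+H$ are those of $N$. By Lemma~\ref{basic}(c) and \eqref{Y}, we also have $[N+H]_\ell\equiv x+\hat y_1 \bmod Q^{B+1}$. Since $P^w(\hat y_1)\equiv0 \bmod Q^B$, it follows that
\begin{equation}\label{id2}
\Phi_1(t+r)=f_{Bw}\big([N]_{\ell-B}\big)\;f_w(x+y_1)\;f_{Bw}\big(P^w(x)+\kappa_w(x,y_1)\big).
\end{equation}

\medskip\noindent\textbf{Step 4: the remaining block.}
At a cost $O(\varrho+1/Q)$, we use the right sides of \eqref{id1} and \eqref{id2} for all pairs $(t,y)$. Fix $t$. For $i\ge2$, \eqref{far} shows that $ar_i(y_i)Z^{-\ell}$ is within $1/Q$ of an integer congruent to $y_i$ modulo $Q$. By Lemma~\ref{basic}(b),
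\[
x\equiv[at+b]_\ell+h'+y_2+\dots+y_K \bmod Q,
\]
where $h'$ is an integer function of $y_2,\dots,y_K$ with $|h'|\le p+K$.

We split the average over $y$ into $O(1)$ terms, according to the values of $h'$ and of $h=\kappa_w(x,y_1)$. Recall that $N$ and $x$ do not depend on $y_1$. In each term, neither do the indicator of the value of $h'$, the factor $f_{Bw}([N]_{\ell-B})$, the factor $f_{Bw}(P^w(x)+h)$ and $e(\beta t_1)$. Let $b_1$ be their product. Let $b_2=\Phi_2(t_2)e(\beta r_1(y_1))$, and $b_i=\Phi_i(t_i)$ for $i\ge3$. The term now has the form of Proposition~\ref{unif}, with $x_0=[at+b]_\ell+h'$. It is $O(\exp(-c\nu^2w))$, and $w\gg\log X$.
\end{proof}

\subsection{A bilinear estimate}

\begin{theorem}\label{bil}
Let $I$ and $I'$ be intervals of at least $X^\varepsilon$ and $QR$ integers respectively. Let $k,k'$ be integers with $1\le k\le Q$. For $m\in I$, let $a_m=km+k'$, $b_m\in\Z$, $\beta_m\in\R$ and $|u_m|\le1$. Let $v(m,t)$ depend only on $t$ and on $m \bmod Q^{J_0}$, with $\E|v(m,t)|^2\le1$. Then
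\[
\Big|\E_{m\in I,\,t\in I'}\;u_m\,v(m,t)\,F(a_mt+b_m)\,e(\beta_mt)\Big|^2\ll X^{-c\nu^2}+\varrho,
\]
where $\varrho$ is the proportion of pairs $(m,t)$ for which $a_mt+b_m$ is exceptional.
\end{theorem}

\begin{proof}
Apply the Cauchy--Schwarz inequality to the average over $t$ and over the class of $m$ modulo $Q^{J_0}$, each class having its weight in $I$. This removes $v$, and bounds the left side by
\[
\E_{m,m'}\Big|\E_{t\in I'}\,F(a_mt+b_m)\,\overline{F(a_{m'}t+b_{m'})}\,e\big((\beta_m-\beta_{m'})t\big)\Big|,
\]
where $(m,m')$ is distributed as in Lemma~\ref{generic}. The pairs that are not generic contribute $O(1/Q)$. To the others we apply Proposition~\ref{two}. As $m$ and $m'$ are each uniform in $I$, the mean proportion of bad $t$ is at most $2\varrho$.
\end{proof}

\section{Primes and squares}\label{s.ps}

We now apply Theorem~\ref{bil} three times. In each case, the periodic factor of \eqref{split} is absorbed in $v(m,t)$.

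\subsection{Arithmetic progressions}

\begin{proposition}\label{typeI}
There is $\varepsilon_0\in(0,1/4]$, depending only on $p$ and $q$, such that for $1\le k\le X^{\varepsilon_0}$, $Y\le X/k$ and $\beta\in\R$,
\[
\sum_{n\le Y}f(kn)e(\beta n)\ll X^{1-c\nu^2}/k .
\]
\end{proposition}

\begin{proof}
Use Notation~\ref{param} with $2X$ in place of $X$ and $\varepsilon=1/5$. Choose $\varepsilon_0\le1/4$ so that $X^{\varepsilon_0}\le Z^{1/2}$ for large $X$. Let $m,t$ range over the integers of $[1,X^{1/4}]$. Replacing $n$ by $n+mt$ changes the sum by $O(X^{1/2})$. So its modulus is at most
\[
O(X^{1/2})+\sum_{n\le X/k}\big|\E_{m,t}\,f(kmt+kn)e(\beta mt)\big| .
\]
All arguments of $f$ lie in $[0,2X]$. By \eqref{split} and Theorem~\ref{bil}, the square of the $n$-th term is $O(X^{-c\nu^2}+\varrho_n)$, where $\varrho_n$ is the proportion of $(m,t)$ for which $kmt+kn$ is exceptional. For fixed $(m,t)$ these integers are distinct, so \eqref{exc} gives $\sum_n\varrho_n\ll X/Z\le(X/k)Z^{-1/2}$. The Cauchy--Schwarz inequality concludes the proof.
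\end{proof}

Theorem~\ref{T3}(b) for $G(n)=g_1n+g_0$ follows from the case $k=1$, by detecting the class of $g_0$ modulo $g_1$ with additive characters.

\subsection{Primes}

\begin{proof}[Proof of Theorem~\ref{T3}(a)]
Apply (F1) with $g(n)=f(n)e(\beta n)$ and $U=X^{\varepsilon_0/2}$. By Proposition~\ref{typeI}, the first two terms are $O(X^{1-c\nu^2}(\log X)^2)$.

We cover the range of the last sum by $O((\log X)^2)$ disjoint boxes $M<m\le2M$, $T<t\le2T$, with $M,T\ge U$ and $MT\le X$. In each box, (F2) removes the condition $mt\le X$, at the cost of a factor $O(\log X)$ and of twists $m^{i\xi}t^{i\xi}$. We have $\Lambda(m)\ll\log X$ and $\E_t|v_t|^2\ll(\log X)^3$. It is therefore enough to prove
\begin{equation}\label{typeII}
\E_{m,t}\,u_mv_t\,f(mt)e(\beta mt)\ll X^{-c\nu^2}
\end{equation}
on such a box, whenever $|u_m|\le1$ and $\E_t|v_t|^2\le1$.

Use Notation~\ref{param} with $X'=4MT\ge X^{\varepsilon_0}$ in place of $X$, and with $\varepsilon=\varepsilon_0/4$. Both sides of the box contain at least $X'^{\varepsilon}$ integers. By \eqref{exc} and the divisor bound, the proportion of pairs for which $mt$ is exceptional is $O(Z^{-1/2})$. Now \eqref{typeII} follows from Theorem~\ref{bil}, with $a_m=m$, $b_m=0$, $\beta_m=\beta m$ and $v(m,t)=v_tf_{J_0w}(mt)$.
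\end{proof}

\subsection{Quadratic polynomials}

Let $G(n)=g_2n^2+g_1n+g_0$, with $g_i\in\N$ and $g_2\ge1$. Implied constants may now depend on $G$. Let $Y$ be a large integer. We use Notation~\ref{param} with $X=G(2Y)\asymp Y^2$ and $\varepsilon=1/3$. For $1\le m\le Y$ and $1\le t\le QR$, put
\[
N(m,t)=G'(m)t+G(m)=G(m+t)-g_2t^2 .
\]
Since $QR\ll Y^{2/3}$, both $N(m,t)$ and $G(m+t)$ lie in $[0,X]$.

\begin{lemma}\label{sqexc}
For each $t$, the proportion of $m\le Y$ for which $N(m,t)$ is exceptional is $O(Z^{-1/2})$.
\end{lemma}

\begin{proof}
As a function of $m$, $N=N(m,t)$ is a quadratic polynomial with non-negative coefficients and leading coefficient $g_2$. Fix $j\in[J_0,J]$. We bound the proportion of $m$ for which $[N]_{j-1}$ is $w$-critical.

\smallskip\noindent\textbf{Case 1: $Z^{j-1}\le Y$.}
By Lemmas~\ref{basic}(b) and~\ref{count}(a), the number $NZ^{1-j}/Q$ must lie, modulo $1$, in a fixed union of $O(Q/Z)$ arcs of length $p/Q$. By (F5) with $H=Q$, each arc receives a proportion
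\[
\ll 1/Q+Z^{(1-j)/2}+(Q/Y)^{1/2}\ll1/Q
\]
of the integers $m$. The total is $O(1/Z)$.

\smallskip\noindent\textbf{Case 2: $Z^{j-1}>Y$.}
Discard the integers $m<YZ^{-1/2}$. The remaining values of $N$ are at least $YZ^{-1/2}$ apart. Each of the $O(XZ^{-j})$ intervals of Lemma~\ref{count}(b) contains $O(Z^{j-1/2}/Y)$ of them. This makes $O(YZ^{-1/2})$ values in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}(b) in degree $2$]
Up to $O(QR/Y)=O(Y^{-1/3})$, the average of $f(G(n))e(\beta n)$ over $n\le Y$ is
\[
\E_{m,t}\,f(G(m+t))\,e(\beta m)e(\beta t).
\]
For large $Y$ we have $g_2t^2\le Q^{24B}\le Z^{J_0-1}$. So Lemma~\ref{shift}, with $y=0$, gives $[G(m+t)]_{J_0}=[N(m,t)]_{J_0}$ unless $N(m,t)$ is exceptional. By \eqref{split} and Lemma~\ref{sqexc}, we may thus replace $f(G(m+t))$ by
\[
f_{J_0w}(G(m+t))\,F(N(m,t)),
\]
with an error $O(Z^{-1/2})$. The first factor depends only on $t$ and on $m \bmod Q^{J_0}$. We conclude by Theorem~\ref{bil} with $a_m=2g_2m+g_1$ and $b_m=G(m)$, and by Lemma~\ref{sqexc} again.
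\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The indicator of $s(n)\equiv r \bmod m$ is $\frac1m\sum_{j=0}^{m-1}e(j(s(n)-r)/m)$. The term $j=0$ gives the main terms. For $j\ne0$, the weight $\phi(a)=ja/m$ has $\nu=\nm{(p-q)j/m}\ge1/m$, and Theorem~\ref{T3} applies. In (a), the factor $\Lambda(n)$ is removed by partial summation, the higher prime powers contributing $O(\sqrt X)$.
\end{proof}

\section{The set of digit sums of primes}\label{s.llt}

It remains to prove Theorem~\ref{T2}, whose notation we keep. Theorem~\ref{T3} controls $e(\alpha s(\wp))$ unless $D\alpha$ is very close to an integer. Small $\alpha$ is treated first for all integers, and then for the primes. Until the final proof, we assume
\[
|\alpha|\le\alpha_0:=L^{-1/2}\log L .
\]

\subsection{A Gaussian law for the integers}

Let $v$ be the least integer with $z^v\ge L^{10}$. For $2v\le i\le L$, Lemmas~\ref{basic}(b) and~\ref{count}(b) show that
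\begin{equation}\label{model}
P^i(n)=P^v\big(\lfloor nz^{v-i}\rfloor\big)\qquad\text{for all but $O(XL^{-10})$ integers $n\le X$.}
\end{equation}
Consequently, a few consecutive digits are almost independent of a distant ancestor.

\begin{lemma}\label{mix}
Let $i,g,g'$ be positive integers with $i\ge2v$ and $i+g'\le L$. Let $\psi$ and $\chi$ be functions on $\Z$ bounded by $1$, where $\psi$ has period $p^g$ and mean zero. Then
\[
\E_{n\le X}\,\psi(P^i(n))\,\chi(P^{i+g'}(n))\ll L^{-10}+p^{v+g}z^{-g'} .
\]
\end{lemma}

\begin{proof}
Let $U=z^{i-v}\ge L^{10}$. By \eqref{model}, we may replace $\psi(P^i(n))$ by $\psi(P^v(\lfloor n/U\rfloor))$. By Lemma~\ref{basic}(d), $\psi\circ P^v$ has period $p^{v+g}$ and mean zero. Each value of $\lfloor n/U\rfloor$ is taken $U+O(1)$ times. So the sum of $\psi(P^v(\lfloor n/U\rfloor))$ over an interval $I$ is $O(|I|/U+Up^{v+g})$. We add these bounds over the $O(Xz^{-i-g'})$ intervals of $[1,X]$ on which $P^{i+g'}$ is constant.
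\end{proof}

Choose positive integers $g_1<g_2\ll\log L$ such that $p^{v+1}z^{-g_1}\le L^{-10}$ and $p^{v+g_1}z^{-g_2}\le L^{-10}$. Put
\[
i_0=\lceil L^{0.55}\rceil,\qquad i_1=\lfloor L\rfloor-g_2,\qquad
\xi_i=d_i-\mu,\qquad T_i=\sum_{i\le j<i_1}\xi_j,\qquad S=T_{i_0}.
\]
These are functions of $n$, and $T_i$ depends only on $P^i(n)$.

\begin{proposition}\label{clt}
$\E_{n\le X}\,e(\alpha S)=\exp(-2\pi^2\sigma^2\alpha^2L)+O(L^{-2/5})$.
\end{proposition}

\begin{proof}
Let $\lambda=\E_{a\in A_p}\,e(\alpha(a-\mu))=\exp(-2\pi^2\sigma^2\alpha^2+O(|\alpha|^3))$. For $i_0\le i<i_1$, put
\[
V=e(\alpha\xi_i)-\lambda\ll|\alpha|,\qquad
W=e\big(\alpha(T_{i+1}-T_{i+g_1})\big)-1\ll|\alpha|g_1 .
\]
Then
\[
e(\alpha T_i)-\lambda e(\alpha T_{i+1})
=Ve(\alpha T_{i+g_1})+VWe(\alpha T_{i+g_2})+O(|\alpha|^3g_1g_2).
\]
As a function of $P^i(n)$, $V$ has period $p$ and mean zero. The factor $W$ involves only the digits $d_j$ with $i<j<i+g_1$. So $VW$ has period $p^{g_1}$ and mean zero, by Lemma~\ref{basic}(d). Lemma~\ref{mix} shows that the first two terms on the right have average $O(L^{-10})$. Since $|\lambda|\le1$ and $T_{i_1}=0$, iteration gives
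\[
\E_{n\le X}\,e(\alpha S)=\lambda^{i_1-i_0}+O\big(L^{-1/2}(\log L)^5\big).
\]
The statement follows, as $i_1-i_0=L+O(L^{0.55})$.
\end{proof}

\subsection{From the integers to the primes}

Fix $r$ coprime to $D$. Let $\Lambda_r(n)=\Lambda(n)$ if $n\equiv r \bmod D$, and $\Lambda_r(n)=0$ otherwise.

\begin{lemma}\label{lowfreq}
Let $E=\exp(L^{0.54})$. If $|\theta|\le1/E$, then
\[
\E_{n\le X}\,\big(\Lambda_r(n)-1/D^*\big)e(\theta n)\ll\exp(-L^{0.53}).
\]
\end{lemma}

\begin{proof}
If $|\theta|\le E/X$, this follows from (F4) by partial summation. Otherwise, $\E_{n\le X}\,e(\theta n)\ll1/E$, and it suffices to bound the sums of $\Lambda(n)e((\theta+j/D)n)$ for $j\in\Z$. Dirichlet's theorem gives a reduced fraction $a/b$ with $b\le XE^{-1/2}$ and $|\theta+j/D-a/b|\le E^{1/2}/(bX)$. As $|\theta|>E/X$, we have $a/b\ne j/D$. Hence $1/(Db)\le|\theta|+E^{1/2}/(bX)$, which forces $b\gg E$. Now (F3) applies.
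\end{proof}

\begin{proposition}\label{cltp}
We have
\[
\E_{n\le X}\,\Lambda_r(n)\,e\big(\alpha(s(n)-\mu L)\big)
=\frac1{D^*}\exp(-2\pi^2\sigma^2\alpha^2L)+O(L^{-1/5}\log L).
\]
\end{proposition}

\begin{proof}
We use $\Lambda_r(n)\ll L$ throughout. For $n\le X$, we have $s(n)-\mu L=S+\sum_{i<i_0}\xi_i+O(\log L)$. The last $i_0$ digits are independent over a period $p^{i_0}\le X$. By Hoeffding's inequality, $|\sum_{i<i_0}\xi_i|\le L^{0.3}$ outside a proportion $O(\exp(-cL^{0.05}))$ of the integers $n\le X$. So we may replace $s(n)-\mu L$ by $S$ within the stated error.

We next approximate $S$ by a trigonometric polynomial. Let $h(x)=d_v(\lfloor p^{v+1}x\rfloor)-\mu$, a step function of period $1$, and let $\theta_i=z^{v-i}p^{-v-1}$. By \eqref{model}, for $i_0\le i<i_1$, we have $\xi_i(n)=h(n\theta_i)$ for all but $O(XL^{-10})$ integers $n\le X$. Let $\tilde h$ be the Fej\'er mean of $h$ of order $\lceil p^{v+1}L^{10}\rceil$. It is real, $|\tilde h|\le p$, and
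\[
\tilde h(x)-h(x)\ll L^{-5}\qquad\text{if }\nm{p^{v+1}x}\ge L^{-5}.
\]
By Lemma~\ref{spacing}, this condition holds at $x=n\theta_i$ for all but $O(XL^{-5})$ integers $n\le X$. Hence $\tilde S(n)=\sum_{i_0\le i<i_1}\tilde h(n\theta_i)$ satisfies $\E_{n\le X}|S-\tilde S|\ll L^{-4}$.

We have $\alpha\tilde S\ll L^{1/2}\log L$ for all $n$. So $e(\alpha\tilde S)$ differs from its Taylor polynomial of degree $d=\lceil L^{0.51}\rceil$ by $O(\exp(-d))$. Since $p^v\le L^{O(1)}$, this polynomial is a finite sum $\sum_\theta c_\theta e(\theta n)$ with, for large $X$,
\[
\sum_\theta|c_\theta|\le L^{O(d)}\le\exp(L^{0.52}),\qquad
|\theta|\le2dL^{10}z^{v-i_0}\le\exp(-L^{0.54}).
\]
Applying Lemma~\ref{lowfreq} to each term, and returning from $\tilde S$ to $S$, we get
\[
\E_{n\le X}\,\big(\Lambda_r(n)-1/D^*\big)e(\alpha S)\ll L^{-3}.
\]
Proposition~\ref{clt} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
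Choose $r$ with $qr\equiv k \bmod D$. It is coprime to $D$. By \eqref{cong}, $D$ divides $s(n)-k$ if and only if $n\equiv r \bmod D$. Hence
\[
\frac{\#\{\wp\le X\mid s(\wp)=k\}}{\pi(X)}=D\int_{-1/(2D)}^{1/(2D)}A(\alpha)\,d\alpha,
\qquad
A(\alpha)=\frac1{\pi(X)}\sum_{\substack{\wp\le X\\ \wp\equiv r\bmod D}}e\big(\alpha(s(\wp)-k)\big).
\]
The prime number theorem gives $\pi(X)\log X=X+O(X/L)$ and $\sum_{\wp\le X}\log(X/\wp)\ll X/L$. Therefore, for all $\alpha$,
\[
A(\alpha)=\E_{n\le X}\,\Lambda_r(n)e\big(\alpha(s(n)-k)\big)+O(1/L).
\]

If $\alpha_0<|\alpha|\le1/(2D)$, the weight $\phi(a)=\alpha a$ has $\nu=D|\alpha|$, so $X^{-c\nu^2}\le\exp(-c(\log L)^2)$. Theorem~\ref{T3}(a), with $\beta\in\frac1D\Z$, then gives $A(\alpha)\ll1/L$.

By Proposition~\ref{cltp}, the range $|\alpha|\le\alpha_0$ contributes
\[
\frac D{D^*}\int_\R e\big(\alpha(\mu L-k)\big)\exp(-2\pi^2\sigma^2\alpha^2L)\,d\alpha
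+O\big(L^{-7/10}(\log L)^2\big),
\]
the Gaussian tails being absorbed in the error term. The integral equals
\[
(2\pi\sigma^2L)^{-1/2}\exp\big(-(k-\mu L)^2/(2\sigma^2L)\big),
\]
which proves the formula. For the last assertion, take $X=z^{k/\mu}$.
\end{proof}

\section{Conclusion}

The digits of an integer in a rational base are not independent as a whole, and the proofs never ask them to be. They rely on the independence of the digits within a few blocks, and on the linearity of the tree, which tells how each block reacts to a shift. The price is a very small exponent $c$ in Theorem~\ref{T3}. We have made no attempt to optimise it.

Degree two is the limit of the argument as it stands. The term $g_2t^2$ is so small that it affects only the lowest blocks, and these are absorbed by a congruence. In degree three, the coefficient of $t^2$ grows with $m$ and affects too many blocks. We have not overcome this difficulty.

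\begin{problem}
Does Theorem~\ref{T1}(b) hold in every rational base for polynomials of degree at least three?
\end{problem}

\end{document}
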